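\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ex}{\mathbf e}
\newcommand{\BD}{\mathbf D}
\newcommand{\cR}{\mathcal R}
\newcommand{\fq}{\mathfrak q}
\newcommand{\st}{\mathsf t}
\newcommand{\Cat}{\operatorname{Cat}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A universal scaling limit for rigid quadrangulations\\ and random flat polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a uniform rigid quadrangulation with $n+1$ convex corners, rescaled by $\sqrt{2n\log n}$, converges in the Gromov--Hausdorff sense to a random flat disk. We construct this disk from a Brownian excursion and an independent Brownian bridge. We also prove that it is universal, in the sense of Donsker's theorem: for any generic list of small plane vectors with sum zero and identity covariance, a uniform flat polygon with these sides converges to the same limit. Both results are obtained from tree bijections.

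The limit is a rotation invariant topological disk with a flat interior and a boundary of Hausdorff dimension two. Its chords in any fixed direction form a Brownian continuum random tree.
\end{abstract}

\section{Introduction}
Bijections with decorated trees lead from the enumeration of planar maps to their large-scale geometry. They are the basis of the convergence of random maps to the Brownian sphere, and of the universality of that limit \cite{LG,Mie}.

A different class of random surfaces arises in Jackiw--Teitelboim (JT) gravity at finite cutoff. Ferrari \cite{Fer1,Fer2} proposed to define the flat theory as a continuum limit of random flat disks, which may overlap themselves when laid out in the plane. He conjectured that the limit does not depend on the discretization and that its boundary has dimension two.

Budd \cite{Budd} introduced rigid quadrangulations as a solvable model of such disks. He counted them through a bijection with maps enumerated by Bousquet-M\'elou and Elvey Price \cite{BMEP}. Zonneveld \cite{Zon} then encoded them by labeled binary trees. His paper ends with the expectation that uniform rigid quadrangulations converge to a universal random flat disk, and with questions about their diameter and about convergence of the trees to a decorated continuum random tree (CRT).

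The strongest result that we know in this direction is due to Ang \cite{Ang}. For a Boltzmann ensemble of rectilinear disks with a long base, he shows that the conformal factor converges to Ferrari's field, locally uniformly away from the rough part of the boundary. He also gives a criterion for other models with a branching Markov property, and he relates the chord lengths to the growth-fragmentation that A\"id\'ekon and Da Silva \cite{ADS} found in a planar Brownian excursion. Ang reports concurrent work of Budd and Curien on metric scaling limits. We have not seen that work, and it may overlap with our construction of the limit and with Theorem~\ref{thm:rigid}.

In this paper we prove convergence of the whole metric space, boundary included, for uniform rigid quadrangulations of a fixed size. We then show that the limit is universal, through an invariance principle in which the sides of the disk are arbitrary prescribed vectors.

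\subsection{Flat disks}
A \emph{flat disk} is a closed topological disk $D$ glued from finitely many Euclidean triangles, with no cone point in the interior. The angles on the boundary are arbitrary. It comes with a \emph{developing map} $f=(x,y):D\to\R^2$, which is an orientation-preserving isometry on each triangle. It also comes with a counterclockwise parametrization $\beta$ of its boundary by $\Sc=\R/\mathbb Z$, and we take $f(\beta(0))=0$.

Pulling back the $\ell^1$ and $\ell^2$ norms gives two path metrics $d_1$ and $d_2$. The second is the intrinsic flat metric. For a disk tiled by unit squares, the first extends the graph distance.

We write $D_n\to D$ if there are correspondences between $D_n$ and $D$ that contain all pairs $(\beta_n(t),\beta(t))$, whose distortions for $d_1$ and $d_2$ tend to zero, and along which $|f_n-f|$ tends to zero uniformly. This implies Gromov--Hausdorff convergence for both metrics.

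To define the limit, let $g\ge0$ and $z$ be continuous functions on $[0,1]$ that vanish at both ends. Put
\[
d_g(s,t)=g(s)+g(t)-2\min_{[s,t]}g ,
\]
and write $s\sim t$ when $d_g(s,t)=0$. The quotient $T_g=\Sc/\!\sim$ is a real tree. For a class $\tau\in T_g$, let $I_\tau$ be the convex hull of $\{z(t):t\in\tau\}$. Set
\[
\Omega(g,z)=\{(\tau,\xi):\tau\in T_g,\ \xi\in I_\tau\}\subset T_g\times\R .
\]
We equip this set with the path metrics $d_1,d_2$ induced by the $\ell^1$ and $\ell^2$ products, and with the curve $\beta(t)=([t],z(t))$. Its developing map is
\begin{equation}\label{eq:Y}
f([t],\xi)=\Big(\xi,\ \int_0^{g(t)}\operatorname{sgn}\big(z(s_r)-z(t_r)\big)\,dr\Big),
\end{equation}
where $[s_r,t_r]$ is the maximal interval around $t$ on which $g\ge r$.

The \emph{Brownian flat disk} is $\BD=\Omega(\ex,B)$, where $\ex$ is a normalized Brownian excursion and $B$ is an independent standard Brownian bridge. The finiteness of its metrics is part of the results below.

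\subsection{Flat polygons with prescribed sides}
Let $v_1,\dots,v_n\in\R^2$ have sum zero, with $n\ge3$, and write $v_I=\sum_{i\in I}v_i$. The list is \emph{generic} if $v_I$ and $v_J$ are linearly independent for all nonempty proper subsets $I,J$ with $J\notin\{I,I^c\}$. A \emph{flat polygon with sides $v$} is a flat disk whose boundary consists of $n$ straight sides that develop, in some order, to $v_1,\dots,v_n$. We will see that there are exactly $(n-2)!$ of them.

\begin{theorem}\label{thm:donsker}
For each $n$ let $v_1,\dots,v_n$ be a generic list, depending on $n$, such that
\[
\max_i|v_i|\to0,\qquad \sum_i v_iv_i^{\mathsf T}\to\mathrm{Id}.
\]
Let $D_n$ be a uniform flat polygon with these sides. Let $\beta_n$ start at a uniform corner and spend time $1/n$ on each side. Then $D_n$ converges to $\BD$ in distribution.
\end{theorem}

The sides may also be random. Let $\rho$ be a bounded density with mean zero and identity covariance, and weight flat $n$-gons by $\prod_i\rho(v_i)$. Since the number of polygons does not depend on $v$, the $v_i$ are distributed as the steps of a random walk bridge. By the local limit theorem, each half of these steps has a bounded density with respect to independent steps. After division by $\sqrt n$ the hypotheses therefore hold in probability, and the limit is again $\BD$.

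\subsection{Rigid quadrangulations}
Consider a flat disk tiled by unit squares, with corners of angle $\pi/2$ (convex) or $3\pi/2$ (concave). A \emph{ray} is a maximal straight line of inner edges. The disk is a \emph{rigid quadrangulation} if every ray runs from a concave corner to a straight boundary vertex. A \emph{row} is a maximal horizontal strip of squares, and columns are defined likewise.

Let $\cR_n$ be the set of rigid quadrangulations rooted at a convex corner and having $n$ other convex corners. Let $\cR_n^\circ$ be the set of their placements in the plane, four for each. We let $\beta$ visit the convex corners at the times $j/(n+1)$, with constant speed in between. Giving the $2n-4$ rows and columns uniform random widths of sum $2n-4$ produces Budd's \emph{uniform rectilinear disk} \cite[Section 1.3]{Budd}.

\begin{theorem}\label{thm:rigid}
A uniform element of $\cR_n^\circ$, with lengths divided by $\varrho_n=\sqrt{2n\log n}$, converges to $\BD$ in distribution. The same holds for the uniform rectilinear disk.
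\end{theorem}

In particular, the graph diameter divided by $\varrho_n$ converges in law to a positive finite variable. The proof also shows that Zonneveld's trees converge to the CRT decorated with the increments of $B$ (Proposition~\ref{prop:fixed}).

The construction of $\BD$ singles out the horizontal direction, but universality removes this asymmetry. Let $\delta_\theta(s,t)$ be the total variation of $x\cos\theta+y\sin\theta$ along the $d_2$-geodesic from $\beta(s)$ to $\beta(t)$.

\begin{theorem}\label{thm:props}
\begin{enumerate}[label=(\roman*),nosep]
\item Almost surely $(\BD,d_2)$ is a CAT(0) space homeomorphic to the closed disk, and $f$ is a local isometry on its interior. Its boundary is $\beta(\Sc)$ and has Hausdorff dimension $2$.
\item The law of $(\BD,d_2,\beta,f)$ is invariant under rotations of $f$. For every $\theta$, the function $\delta_\theta$ has the law of the CRT metric $d_\ex$.
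\item We have $d_2(\beta(s),\beta(t))=\frac12\int_0^\pi\delta_\theta(s,t)\,d\theta$, and
\[
\E\,d_2(\beta(0),\beta(t))=\sqrt{2\pi t(1-t)}=2\,\E\,|f(\beta(t))| .
\]
\end{enumerate}
\end{theorem}

\subsection{Sketch of proof and outline}
The horizontal chords of a flat disk form a tree. In section~\ref{sec:chords} we show that the disk converges once this tree and the abscissa of the boundary converge, provided that the tree of vertical chords is tight. In our models the last condition follows from a quarter turn.

In section~\ref{sec:trees} we encode flat polygons by plane trees, and these trees by permutations of the sides. In section~\ref{sec:donsker} we compare the permutation with the true order of the sides along the boundary, which proves Theorem~\ref{thm:donsker}.

In section~\ref{sec:rigid} we prove Theorem~\ref{thm:rigid}. We find the tree of a rigid quadrangulation inside a uniform binary tree with about $\frac14n\log n$ leaves, which explains the logarithm. This gives convergence for a slightly randomized size, and a local estimate removes the randomization.

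Theorem~\ref{thm:props} is proved in section~\ref{sec:props}, and section~\ref{sec:outlook} discusses sampling and open questions.

\section{Chord trees}\label{sec:chords}
A flat disk $D$ is simply connected and has no interior cone point, so it is CAT(0) for $d_2$. Geodesics are therefore unique, and they move no more than their endpoints do \cite{BH}.

A \emph{chord} is a connected component of a level set of $y$. Let $d_y(a,b)$ be the least total variation of $y$ along a path from $a$ to $b$, and define $d_x$ likewise. The chords are the points of a finite metric tree with distance $d_y$, and the boundary runs once around this tree. Hence
\[
d_y(\beta(s),\beta(t))=d_h(s,t),\qquad\text{where } h(t)=d_y(\beta(0),\beta(t)).
\]
We call $(h,x\circ\beta)$ the \emph{coding pair} of $D$.

Two horizontal directions at a point make an angle that is a multiple of $\pi$, so chords are convex. A geodesic thus projects to the tree without backtracking, and it minimizes the variation of $y$. It minimizes that of $x$ for the same reason. Consequently
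\begin{equation}\label{eq:l1}
d_2\le d_1=d_x+d_y .
\end{equation}

We call a pair $(g,z)$ \emph{regular} if $g>0$ on $(0,1)$, every class of $\sim$ has at most three points, and $z$ is injective on every class. A class is \emph{plain} if it has exactly two points. Only countably many classes have three points, and any pair $s\sim t$ in such a class is a limit of plain classes.

\begin{lemma}\label{lem:BM}
The pair $(\ex,B)$ is almost surely regular. Moreover, suppose that a copy $(\ex',B')$ is coupled with it so that $\ex$ and $\ex'$ define the same relation $\sim$, and $B_t-B_s=B'_t-B'_s$ whenever $s\sim t$. Then $(\ex',B')=(\ex,B)$ almost surely.
\end{lemma}
\begin{proof}
Local minima of $\ex$ are distinct, so classes have at most three points. For injectivity, which also appears in \cite{ADS}, fix a rational time $q$. On compact subintervals of $(0,1)$, the increments of $(\ex,B)$ seen from $q$ are absolutely continuous with respect to two-sided planar Brownian motion.

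For that motion, record the second coordinate when the first one passes below $-r$, forwards and backwards in time. This gives two independent symmetric Cauchy processes in $r$, which have no common jump. If $s<q<t$ and $s\sim t$, then $B_t-B_s$ is a value or a left limit of their difference at some $r>0$. It is nonzero because points are polar for the Cauchy process.

For the second claim fix $t$. The maximal intervals $[s,s']\subset[t,1]$ with $s\sim s'$ are the excursions of $\ex$ above its running minimum after time $t$. The number of those longer than $\varepsilon$ is asymptotic to $\ex(t)\sqrt{2/(\pi\varepsilon)}$, so they determine $\ex(t)$. Their total length is $1-t$. Hence the increments of $B$ over those longer than $\varepsilon$ have a sum that tends to $-B_t$ in $L^2$.
\end{proof}

\begin{proposition}\label{prop:crit}
Let $D_n$ be flat disks whose coding pairs converge uniformly to a regular pair $(g,z)$. Suppose that the functions $(s,t)\mapsto d_x(\beta_n(s),\beta_n(t))$ are equicontinuous. Then $D_n\to\Omega(g,z)$.
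\end{proposition}
\begin{proof}
\emph{Step 1: compactness.} By \eqref{eq:l1} the curves $\beta_n$ are equicontinuous. Each point of $D_n$ lies on a horizontal segment with both ends on the boundary, and such a segment is a geodesic. The $D_n$ are therefore uniformly totally bounded.

Along a subsequence they converge to a compact space $(X,d_1,d_2,\beta,f)$, which is CAT(0) for $d_2$. We may assume that the projections to the chord trees converge to a map $\pi:X\to T_g$. Write $d$ for either metric and $\|\cdot\|$ for the matching norm. The map $\Pi=(\pi,x):X\to T_g\times\R$ is $1$-Lipschitz. It suffices to identify $X$ with $\Omega=\Omega(g,z)$.

\emph{Step 2: $\Pi$ is a homeomorphism onto $\Omega$.} A plain class $\{s,t\}$ is the limit of the endpoint times of straight chords of $D_n$. These chords converge to the $d_2$-geodesic from $\beta(s)$ to $\beta(t)$. On that geodesic $\pi$ is constant, and $d$ is the difference of abscissas.

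By density the same holds for all $s\sim t$. For a class with three points, the two shorter geodesics concatenate to the longest one, since their lengths add up. Thus each $\tau$ has a geodesic $\xi\mapsto c(\tau,\xi)$, defined for $\xi\in I_\tau$, with $\Pi(c(\tau,\xi))=(\tau,\xi)$.

The map $c:\Omega\to X$ is continuous, because $\sim$ is closed and geodesics depend continuously on their endpoints. It is onto, because every point of $X$ is a limit of points on horizontal segments. So $c=\Pi^{-1}$.

Since $d$ is a geodesic metric and $\Pi$ is $1$-Lipschitz, $d$ dominates the path metric of $\Omega$. The next two steps prove the reverse inequality.

\emph{Step 3: rectangles.} Let $\tau\ne\tau'$ be plain. Their four points cut $\Sc$ into four arcs, two of which join $\tau$ to $\tau'$. Suppose that $z<\min(\xi,\xi')$ on one of these two arcs and $z>\max(\xi,\xi')$ on the other. We claim that
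\begin{equation}\label{eq:rect}
d\big(c(\tau,\xi),c(\tau',\xi')\big)\le\big\|\big(d_g(\tau,\tau'),\,\xi-\xi'\big)\big\| .
\end{equation}
Take approximating chords in $D_n$. Start on the first one, at an abscissa between $\xi$ and $\xi'$, and move vertically into the region between the chords. For large $n$ this segment cannot hit the two boundary arcs. It cannot return to the first chord either, so it ends on the second. These segments sweep out a rectangle whose height is at most the $d_y$-distance between the chords. Its diagonal gives \eqref{eq:rect}.

\emph{Step 4: the upper bound.} Let $\gamma$ be a path of finite length in $\Omega$ from $(\tau_0,\xi_0)$ to $(\tau_1,\xi_1)$. By Step 2 we may assume $\tau_0\neq\tau_1$. Parametrize the tree segment between them by arc length, as $\tau(r)$ for $r\in[0,L]$. Let $\xi(r)$ be the abscissa at which $\gamma$ first meets the fiber over $\tau(r)$, except that $\xi(L)=\xi_1$.

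For a function $\zeta$ with $\zeta(r)\in I_{\tau(r)}$, put $c_\zeta(r)=c(\tau(r),\zeta(r))$. Let $\Lambda_\zeta(r,r')$ be the supremum of the lengths of polygonal lines inscribed in the graph of $\zeta$ over $[r,r']$. Then $\Lambda_\xi(0,L)$ is at most the length of $\gamma$, and $\xi$ has one-sided limits. By Step 2 it suffices to prove
\begin{equation}\label{eq:upper}
d(c_\xi(r),c_\xi(r'))\le\Lambda_\xi(r,r')\qquad\text{for }0<r<r'<L .
\end{equation}

Call $u$ plain if $\tau(u)$ is. As a plain $u$ tends to $u_*\in(0,L)$ from one side, the two points of $\tau(u)$ converge monotonically to two distinct points of $\tau(u_*)$. By regularity, $I_{\tau(u)}$ then converges to a nondegenerate interval. By compactness there are $\delta>0$ and a step function $m(u)\in I_{\tau(u)}$ on $[r,r']$ that stays at distance at least $\delta$ from the ends of $I_{\tau(u)}$, for all but finitely many plain $u$.

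Fix $\lambda\in(0,1)$ and let $\zeta=(1-\lambda)\xi+\lambda m$. This function has the same property with $\lambda\delta$ in place of $\delta$. Let $u,u'$ be plain, close to $u_*$, and on the same side of it. Then $z$ oscillates by less than $\lambda\delta/2$ on each arc joining $\tau(u)$ to $\tau(u')$, so \eqref{eq:rect} applies to $c_\zeta(u)$ and $c_\zeta(u')$. Letting $u'\to u_*$, and moving along the fiber over $\tau(u_*)$ if $\zeta$ jumps there, we get
\[
d(c_\zeta(u),c_\zeta(u_*))\le\Lambda_\zeta(u,u_*)\qquad\text{for all plain $u$ near $u_*$.}
\]
Finitely many such neighborhoods cover $[r,r']$. Therefore
\[
d(c_\zeta(r),c_\zeta(r'))\le\Lambda_\zeta(r,r')\le(1-\lambda)\Lambda_\xi(r,r')+\lambda\Lambda_m(r,r').
\]
Letting $\lambda\to0$ proves \eqref{eq:upper}.

\emph{Step 5: the developing map.} In $D_n$, the part beyond a straight chord lies above it exactly when $\beta_n$ meets the right end of the chord first. So $y$ is given in $D_n$ by the integral in \eqref{eq:Y}. The signs converge at every plain class, and dominated convergence gives \eqref{eq:Y} in $X$.
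\end{proof}

By Skorokhod's theorem, random flat disks thus converge to $\BD$ as soon as their coding pairs converge in law to $(\ex,B)$ and the functions $d_x(\beta_n(\cdot),\beta_n(\cdot))$ are tight. In what follows we use that theorem freely, and treat convergence in law along a subsequence as almost sure convergence.

\section{Admissible trees}\label{sec:trees}
Fix a generic list $v_i=(x_i,y_i)$. After an arbitrarily small rotation, which does not affect Theorem~\ref{thm:donsker}, both coordinates of every proper subset sum are nonzero.

Color $i$ black if $y_i>0$ and white otherwise. A plane tree on $\{1,\dots,n\}$ is \emph{admissible} if every edge has one endpoint of each color, and if removing any edge leaves the black endpoint in a component $I$ with $y(v_I)>0$.

These are the weighted trees counted by Kochetkov \cite{Koc}. Their number $(n-2)!$ also counts meromorphic differentials with one zero and prescribed generic residues at simple poles \cite{Sug,GT}, and Gendron and Tahar \cite{GT} relate such differentials to trees by flat geometry. We need an explicit form of the correspondence. It uses the decomposition into monotone pieces known from polygon triangulation \cite{FM}.

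\begin{proposition}\label{prop:bij}
Flat polygons with sides $v$ are in bijection with admissible trees.
\end{proposition}
\begin{proof}
From each corner draw all horizontal segments into the interior, up to the boundary. Distinct corners have distinct heights, so no segment ends at a corner. The pieces are convex and have no corner at an intermediate height. They are thus trapezoids, possibly triangles. Each has its right wall in a black side, its left wall in a white side, and exactly one corner on each of its top and bottom. Join these two corners by a straight \emph{transversal}.

The half-trapezoids along side $i$ form a region $M_i$. It is bounded by that side and by a chain of transversals along which $y$ is monotone. If the chain has a single link, $M_i$ is just the side itself. The transversals are non-crossing crosscuts, so the adjacency graph of the $M_i$ is a plane tree. A transversal, oriented upwards, develops to the sum of the sides in the component of its black endpoint. Hence the tree is admissible.

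Conversely, take an admissible tree. Let $C_1,\dots,C_k$ be the components left by removing a vertex $i$, in cyclic order. The vectors $v_i,v_{C_1},\dots,v_{C_k}$ sum to zero, and every $y(v_{C_j})$ has the sign opposite to $y_i$. The numbers $\det(v_i,v_{C_j})$ sum to zero, and by genericity no proper subsum vanishes. By the cycle lemma there is exactly one cyclic shift of the $C_j$ such that
\begin{equation}\label{eq:left}
\text{the closed path with steps }v_i,v_{C_1},\dots,v_{C_k}\text{ stays to the left of }v_i .
\end{equation}
This path bounds a region $M_i$. Gluing the $M_i$ along the edges of the tree gives a disk with all vertices on its boundary, that is, a flat polygon. The horizontal segments from its corners are those running from the chain of each $M_i$ to side $i$. The two constructions are therefore inverse to each other.
\end{proof}

Note that the boundary of the polygon follows the contour of the tree. It lists each vertex $i$ at the one visit selected by \eqref{eq:left}.

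Now root the tree at an edge. Follow the contour around the component of the black endpoint, and then around that of the white endpoint. Let $\sigma^+$ be the ordering that lists black vertices at their first visit and white vertices at their last visit. An encoding of weighted trees by permutations was given by Lu and Song \cite{LS}. We include a proof of the version that we use.

\begin{lemma}\label{lem:words}
The map $\sigma^+$ is a bijection from edge-rooted admissible trees to orderings in which all proper partial sums of the $y_i$ are positive.
\end{lemma}
\begin{proof}
The weight of a word is the sum of its $y_i$. Call a word black if its weight is positive and smaller than that of every nonempty proper prefix. Call it white if its weight is negative and all nonempty proper prefixes have positive weight.

Cutting at successive new minima writes a black word uniquely as a black letter followed by white words. By time reversal, a white word is uniquely a sequence of black words followed by a white letter. Conversely, such a concatenation is a black or white word whenever its weight has the right sign. Finally, an ordering as in the statement is uniquely a black word followed by a white word, cut at the least proper partial sum. Iterating these decompositions gives the tree, and the sign conditions are exactly admissibility.
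\end{proof}

By the cycle lemma there are $(n-1)!$ such orderings. Each tree has $n-1$ edges, so there are $(n-2)!$ polygons.

\section{The invariance principle}\label{sec:donsker}
Root the tree of $D_n$ at a uniform edge. The contour gives three orderings of the sides: $\sigma^+$, the ordering $\sigma^-$ defined with the colors exchanged, and the true boundary order $\sigma$. All three go around the black component first. Let $Z^+,Z^-,Z:[0,1]\to\R^2$ be the corresponding piecewise linear walks. For now we start $\beta_n$ where $\sigma$ starts, so that $Z=f\circ\beta_n$.

For a non-root edge $e$, let $S(e)$ be the set of vertices beyond $e$. The \emph{ancestors} of $e$ are the vertices between the root edge and $e$. In each ordering $S(e)$ fills an interval of time, starting at $s^+(e)$, $s^-(e)$ and $s(e)$ respectively. All three walks have increment $v_{S(e)}$ over their interval.

The sets of vertices that precede $S(e)$ differ only by ancestors. So there is a vector $U(e)$ such that
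\begin{equation}\label{eq:U}
Z^+(s^+(e))=U(e)+\sum_{\text{black}}v_i,\qquad
Z^-(s^-(e))=U(e)+\sum_{\text{white}}v_i,\qquad
Z(s(e))=U(e)+\sum_{\text{early}}v_i .
\end{equation}
The sums run over ancestors of $e$, and an ancestor is \emph{early} if $\sigma$ lists it before $S(e)$.

\begin{proof}[Proof of Theorem~\ref{thm:donsker}]
\emph{Step 1: two Brownian limits.} The walk of a uniform permutation of the $v_i$ converges to a planar Brownian bridge \cite[Theorem 24.1]{Bil}. By Lemma~\ref{lem:words}, $Z^+$ is such a walk shifted cyclically to the minimum of its second coordinate. Vervaat's theorem \cite{Ver} gives $Z^+\to(B,\ex)$.

The two components of the root edge are separated at the least proper partial sum, so one of them has $o(n)$ vertices. Up to a cyclic shift by $o(1)$, the walk $Z^-$ is thus the walk of Lemma~\ref{lem:words} for the weights $-y_i$. Along a subsequence we have jointly $Z^-\to(B',-\ex')$, where $(\ex',B')$ is a copy of $(\ex,B)$.

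Next we bound the number of ancestors. Consider a vertex with at least $\delta n$ descendants. In $\sigma^+$ it is the first or last letter of a black or white word of that length. Its time is therefore within $o(1)$ of the set of $s$ such that $\ex\ge\ex(s)$ on $[s,s+\delta]$ or on $[s-\delta,s]$. This set is compact and Lebesgue null, so there are $o(n)$ such vertices. An edge has at most $\delta n$ other ancestors. As $\delta$ is arbitrary, $s^+(e)$, $s^-(e)$ and $s(e)$ differ by $o(1)$, uniformly in $e$.

\emph{Step 2: the two limits agree.} Fix $t_*\in(0,1)$. The \emph{spine} is the path from the root edge to the vertex at time $t_*$ in $\sigma^+$. Along it, the heights $y(Z^+(s^+(e)))$ rise from $o(1)$ to $\ex(t_*)+o(1)$, in steps of at most $\max|y_i|$. Over the interval of $S(e)$, the walk $y(Z^+)$ stays above its initial value and returns to it, both up to $o(1)$.

Let $[s_r,t_r]$ be the maximal interval around $t_*$ on which $\ex\ge r$, and call the level $r$ plain if $\{s_r,t_r\}$ is a plain class. For each plain $r<\ex(t_*)$ there is then a spine edge $e_r$ whose interval converges to $[s_r,t_r]$.

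Reading the same set $S(e_r)$ in $\sigma^-$ shows that $s_r$ and $t_r$ are equivalent for $\ex'$, and that $B$ and $B'$ have the same increment between them. Such pairs are dense among all equivalent pairs, and the roles of $\sigma^+$ and $\sigma^-$ can be exchanged. Lemma~\ref{lem:BM} gives $(\ex',B')=(\ex,B)$.

\emph{Step 3: tightness.} For a vertex $i$, let $A(i)$ be the sum of $|y_j|$ over its strict ancestors $j$. Subtracting the first two identities in \eqref{eq:U} shows that the sum of $|y_j|$ over the ancestors of $e$ is $2\ex(s(e))+o(1)$. The same holds at the other end of the interval of $S(e)$.

In $\sigma$, each vertex is adjacent to an end of the interval of its parent edge or of a child edge. Hence a vertex $i$ at time $s$ has $A(i)=2\ex(s)+o(1)$. If $i,i'$ are at times $s<t$ and $j$ is their last common ancestor, then an end of the interval of a child edge of $j$ lies between them. So $A(j)\ge2\min_{[s,t]}\ex-o(1)$. If they are on opposite sides of the root edge, this minimum is itself $o(1)$.

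Each region $M_j$ has $d_y$-diameter $|y_j|$. Passing through the regions on the tree path from $i$ to $i'$ gives, uniformly in $s$ and $t$,
\[
d_y(\beta_n(s),\beta_n(t))\le2d_\ex(s,t)+o(1).
\]
Thus $d_y$ is tight on the boundary. The hypotheses are invariant under a quarter turn, and tightness does not depend on the starting point of $\beta_n$. So $d_x$ is tight as well. Along a further subsequence, the coding pairs converge jointly with the walks to a continuous pair $(h,z)$.

\emph{Step 4: identification.} Fix plain levels $r<r'<\ex(t_*)$ and consider the spine from $e_r$ to $e_{r'}$. Put $X(e)=x(v_{S(e)})$. Any limit of the intervals of these edges joins two distinct equivalent times. By regularity there is $\delta>0$ such that $|X(e)|\ge\delta$ on this part of the spine, for large $n$.

Choose $\kappa>0$ such that $B$ oscillates by less than $\delta/4$ on intervals of length $\kappa$. Let $i$ be a spine vertex between the edges $e$ and $e'$. Call it \emph{thin} if $|S(e)|-|S(e')|\le\kappa n$. At most $1/\kappa$ spine vertices are not thin.

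Let $i$ be thin. Two of the components around $i$ are large: the parent component, with abscissa sum $-X(e)$, and $S(e')$, with abscissa sum $X(e')$. Any run of consecutive other components is a short interval of $\sigma^+$, so its abscissa sum is less than $\delta/3$ in absolute value. In particular $X(e)$ and $X(e')$ have the same sign.

By \eqref{eq:left}, the first large step after $v_i$ points to the left if $i$ is black, and to the right if $i$ is white. Suppose that $X(e)<0$. If $i$ is black, the cyclic order is $i$, $S(e')$, parent, so $i$ is early. If $i$ is white, it is $i$, parent, $S(e')$, so $i$ is not early. In both cases the transversal $e'$ lies above the transversal $e$ in $M_i$. If $X(e)>0$, all these conclusions are reversed.

Along a stretch of thin vertices, \eqref{eq:U} now shows that $Z(s(e))$ has exactly the increments of $Z^+(s^+(e))$, or exactly those of $Z^-(s^-(e))$. Moreover the transversals of the stretch are crossed by a path on which $y$ is monotone. By Step 2, across the stretch the abscissa changes as $B$ does and the distance $d_y$ is the increment of $\ex$, up to $o(1)$.

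A vertex that is not thin contributes an error $O(\max|v_i|)$. A path from $\beta_n(0)$ must cross the spine transversals in order, and each has $d_y$-diameter $o(1)$, so the distances add up. We conclude that
\[
z(s_{r'})-z(s_r)=B(s_{r'})-B(s_r),\qquad h(s_{r'})-h(s_r)=r'-r .
\]
For almost every $t_*$, we have $s_r\to0$ as $r\downarrow0$ and $s_{r'}\to t_*$ as $r'\uparrow\ex(t_*)$. Hence $(h,z)=(\ex,B)$.

Finally, moving the start of $\beta_n$ to a uniform corner re-roots the CRT and shifts $B$ cyclically, at an independent uniform time. This preserves the law of $(\ex,B)$. Proposition~\ref{prop:crit} completes the proof.
\end{proof}

\section{H-trees and Q-trees of large size}\label{sec:rigid}
\subsection{The encoding}
We recall what we need from \cite{Zon}. Consider rooted binary plane trees with integer labels on the edges. The \emph{size} $|\cdot|$ is the number of leaves, and the \emph{base} is the label of the root edge. An internal vertex with parent label $p$ and child labels $a,b$ has \emph{excess} $a+b+1-p$.

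In an \emph{H-tree}, the label $0$ occurs exactly on the leaf edges. Excesses are nonnegative, and they vanish unless $\mathbf 1_{p\le0}<\mathbf 1_{a\le0}+\mathbf 1_{b\le0}$. In a \emph{pre-Q-tree}, leaf edges have nonpositive labels and all excesses vanish.

In both cases, always following the first nonpositive child splits the nonpositive edges into \emph{paths} that end at leaves. A \emph{Q-tree} is a pre-Q-tree in which the last label of every path is strictly the largest on that path. To \emph{graft} a pre-Q-tree of base $0$ at a leaf edge with label $-g$, lower the labels of its root path by $g$ and identify its root edge with the leaf edge.

The following facts are proved in \cite[Sections 2--5]{Zon}. We order children counterclockwise, which is harmless because the class of H-trees is mirror symmetric.
\begin{enumerate}[label=(Z\arabic*)]
\item H-trees of base $p$ encode the base-$p$ rigid quadrangulations of \cite{Zon}. For $p>0$ these have a bottom side of length $p$ between two convex corners. For $p<0$ they have a top side of this kind, through which $|p|-1$ downward rays enter. Internal vertices are the other horizontal sides, leaves are the other convex corners, and the remaining edges are the rows. The label of a row is $\pm(1+k)$, where $k$ downward rays cross it. The sign is $+$ if the part beyond the row lies above it. The excess of a side is between $j$ and $j+2$, where $j$ downward rays end on it.
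\item Lower each path by the excess at the vertex where it starts. For $p\ge0$ this is a bijection from H-trees to Q-trees of base $p$. For $p<0$, lowering also the root path by $p'-p$ gives a bijection from H-trees with base $p'\in[p,0]$ to Q-trees of base $p$.
\item Every pre-Q-tree arises in a unique way by grafting pre-Q-trees of base $0$ at all leaves of a Q-tree. There are $\Cat_j\binom{2j-p}{j}$ pre-Q-trees of base $p$ and size $j+1$, where $\Cat_j$ is the Catalan number.
\end{enumerate}
Write $H^{(p)},Q^{(p)},\hat Q^{(p)}$ for the generating functions of H-, Q- and pre-Q-trees by size, and $\st(R)=\hat Q^{(0)}(R)$. Then $Q^{(p)}(\st(R))=\hat Q^{(p)}(R)$, and $\st_c:=\st(1/16)=1/(4\pi)$. We also use the asymptotics \cite[Theorem 1]{Budd}, which rest on \cite{BMEP}:
\begin{equation}\label{eq:mu}
\mu_m:=|\cR_m^\circ|\,\st_c^m\sim\frac1{4m^2\log^2m}.
\end{equation}

To root at a corner, call a pre-Q-tree of base $0$ \emph{primitive} if both subtrees at its root vertex are Q-trees.

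\begin{lemma}\label{lem:prim}
For $m\ge3$, the set $\cR^\circ_m$ is in bijection with primitive trees of size $m$.
\end{lemma}
\begin{proof}
Take the root corner as the root edge, and the horizontal side $\Sigma$ that contains it as the root vertex. Suppose that the corner is the left end of $\Sigma$. The two children are the row that spans $\Sigma$, and the corner or row at the right end of $\Sigma$.

If $\Sigma$ is a bottom side, the spanning row has a label $a\ge1$, and the other child can have any label $b\in[-a,0]$. If $\Sigma$ is a top side, the child at its right end has a label $a\ge0$. The spanning row then has label $b=-a-1$, since a concave right end emits one more downward ray.

As in \cite[Section 2]{Zon}, the two parts are arbitrary rigid quadrangulations of bases $a$ and $b$. They are glued back by matching the downward rays and extending the upward ones. So we obtain all pairs of H-trees with bases $a\ge0$ and $b\in[-a-1,0]$, apart from $a=b=0$, which has size $2$.

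By (Z2) these correspond to pairs of Q-trees of bases $a$ and $-a-1$. The negative child comes first in counterclockwise order. Roots at right ends give the other order.
\end{proof}

Each edge now has an H-label, given by (Z1), and a Q-label in the primitive tree. Their difference is the \emph{shift} of the edge. It vanishes on positive edges, is constant on paths, and is at most $2$ plus the number of downward rays ending on some side.

\begin{lemma}\label{lem:rays}
There is a constant $C$ such that the following holds with probability tending to one for a uniform element of $\cR_m^\circ$. Among any $\ell$ consecutive vertical rays crossing a row, the number of downward ones differs from $\ell/2$ by at most $C\sqrt{\ell\log m}$. In particular all excesses and shifts are $O(\log m)$.
\end{lemma}
\begin{proof}
Mark a row crossed by $a$ downward and $b$ upward rays, and cut along its midline. Erase from each half the rays coming from the other half. This leaves rigid quadrangulations of bases $a+1$ and $b+1$, one of them upside down, with total size $m+1$. Together with the root and the word of directions, they determine the original.

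By (Z2) and (Z3), $H^{(p)}(\st_c)=\hat Q^{(p)}(1/16)\le2^{-p}$ for $p>0$. With \eqref{eq:mu}, the expected number of rows with a given word of length $k$ is therefore $O(m^42^{-k})$. Since $k\le m$, Hoeffding's inequality and a union bound give the first claim. The rays ending on a bottom side are consecutive in the row above it and are all downward, which gives the second.
\end{proof}

\subsection{Convergence for a randomized size}
For a labeled tree of size $m$, let $h$ be its contour function, timed so that leaf $j$ is visited at time $j/(m+1)$. Let $W$ be the walk whose $j$th step, made at that time, is $1$ plus the Q-label of leaf $j$. The increment of $W$ over the leaves beyond an edge is $1$ plus the Q-label of that edge.

A uniform pre-Q-tree of base $0$ and size $N$ is a uniform binary tree with independent geometric leaf labels conditioned on their sum. The steps of $W$ have mean $0$ and variance $2$ before conditioning. By the classical limit theorems \cite{Ald,MM,Bil},
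\begin{equation}\label{eq:preQ}
(h,-2W)/\sqrt{8N}\to(\ex,B).
\end{equation}
The next lemma finds one large primitive tree inside this tree. It is an instance of the condensation studied by Kortchemski and Richier \cite{KR}.

\begin{lemma}\label{lem:avg}
Fix $\eta>0$. Choose $m\in[n,(1+\eta)n]$ with probability proportional to $\mu_m$, and a uniform primitive tree $P$ of size $m$. Then its functions satisfy $(h,-2W)/\varrho_m\to(\ex,B)$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Graft on the leaves of $P$ independent pre-Q-trees $\fq_1,\dots,\fq_m$ of base $0$, with law $16^{-|\cdot|}/\st_c$. By (Z3), $\Prob(|\fq_i|=k)\sim1/(4k^2)$. The weak law of large numbers gives, in probability,
\begin{equation}\label{eq:lln}
\max_{k\le m}\Big|\sum_{i\le k}|\fq_i|-\frac k4\log n\Big|=o(n\log n).
\end{equation}
Independently, choose a pre-Q-tree $\mathfrak o$ of base $0$ with a marked leaf and $j\le n$ other leaves, with probability proportional to $16^{-j}$. Graft the previous tree at the marked leaf edge $e$, and call the result $\fq$.

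The two normalizing constants are
\[
K_1=\sum_{j\le n}\binom{2j}{j}^216^{-j}\sim\frac{\log n}\pi,\qquad
K_2=\sum_{n\le m\le(1+\eta)n}\mu_m\sim\frac{\eta}{1+\eta}\,\frac1{4n\log^2n}.
\]
Each outcome $(\mathfrak o,P,(\fq_i))$ has probability $16^{-|\fq|}/(K_1K_2)$.

On the event \eqref{eq:lln}, the tree $\fq$ determines the outcome. To see this, consider the nonpositive edges of $\fq$ that are not followed by a larger label on their path. The edge $e$ is one of them. No other non-leaf edge of $P$ is, because the two subtrees of $P$ are Q-trees. Each $\fq_i$ holds fewer than half of the leaves. So $e$ is the farthest such edge from the root that carries more than half of the leaves. Given $e$, we recover the outcome by (Z3).

On the same event, $|\fq|$ lies between $(\frac14-o(1))n\log n$ and $(\frac14+o(1))(1+\eta)n\log n$. The pre-Q-trees of base $0$ and size $N$ have total weight $16^{-N}\Cat_{N-1}\binom{2N-2}{N-1}\sim1/(16\pi N^2)$. The total weight in this range of sizes is therefore asymptotic to
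\[
\frac\eta{1+\eta}\,\frac1{4\pi n\log n}\sim K_1K_2 .
\]
It follows that the law of $\fq$ is within $o(1)$, in total variation, of the normalized weight on that range. Under this law $\fq$ is uniform given its size, so \eqref{eq:preQ} holds for $\fq$.

By \eqref{eq:lln}, the $k$th leaf of $P$ is visited in $\fq$ at time $k/m+o(1)$, uniformly in $k$. The edge $e$ is entered at time $o(1)$, and so at height $o(\varrho_n)$. Grafting $\fq_i$ preserves the increment of $W$. Grafting at $e$ lowers a single step, by at most the largest absolute leaf label of $\fq$, which is $o(\varrho_n)$. Since $8|\fq|\sim2m\log m$, the lemma follows.
\end{proof}

\subsection{Convergence for a fixed size}
For $p<0$, let $V_p$ be the size of an H-tree of base $p$ chosen with probability proportional to $\st_c^{\text{size}}$.

\begin{lemma}\label{lem:local}
Uniformly in $p<0$ and $k\ge3$,
\[
\Prob(V_p=k)\le\frac{Cp^2}{k^2\log k},\qquad |\Prob(V_p=k+1)-\Prob(V_p=k)|\le\frac{Cp^2}{k^3\log k}.
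\]
\end{lemma}
\begin{proof}
Put $\ell=-p$. By (Z2), $H^{(-\ell)}=Q^{(-\ell)}-Q^{(-\ell+1)}$. Hence
\[
2^{-\ell}H^{(-\ell)}(\st_c)=\frac1{16}\sum_{j\ge1}\frac{\Cat_j}{4^j}\binom{2j+\ell-1}{j-1}2^{-2j-\ell}\ge\frac c{\ell^2},
\]
as the terms with $\ell^2\le j\le2\ell^2$ show. Set $b_k=2^{-\ell}\st_c^k[\st^k]Q^{(-\ell)}$. It suffices to show that $b_k=O(1/(k^2\log k))$ and $b_{k+1}-b_k=O(1/(k^3\log k))$, uniformly in $\ell\ge0$.

We have $\binom{2j+\ell}{j}=\frac2\pi\int_0^{\pi/2}(2\cos\theta)^{2j+\ell}\cos(\ell\theta)\,d\theta$. With $s=16R$, summation gives
\[
G_\ell(s):=2^{-\ell}\frac{d\hat Q^{(-\ell)}}{dR}=\frac2\pi\int_0^{\pi/2}\frac{\cos^\ell\theta\,\cos\ell\theta}{\sqrt{1-s\cos^2\theta}}\,d\theta,\qquad
\varphi(s):=\frac{\st(R)}{\st_c}=\int_0^{\pi/2}\frac{s\,d\theta}{1+\sqrt{1-s\cos^2\theta}} .
\]
Both functions are analytic off $[1,\infty)$. Moreover $\varphi(1)=1$ and $\varphi'=\frac\pi4G_0$.

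For fixed $s$, the integrand of $\varphi(s)/s$ stays in one quadrant. So $\varphi$ has only its simple zero at $0$, and $|\varphi(s)|\ge c|s|^{1/2}$ for $|s|\ge1$. Also $G_\ell$ is bounded for $|s|\ge2$ and has at most a logarithmic singularity at $1$. We may thus move the contour in Lagrange's formula onto the cut:
\[
b_k=\frac1{16k}\,\frac1{2\pi i}\oint G_\ell\,\varphi^{-k}\,ds=\frac1{16\pi k}\int_0^\infty\Im\big[G_\ell\,\varphi^{-k}\big](1+u+i0)\,du .
\]

On the upper side of the cut, $(1-s\cos^2\theta)^{-1/2}$ has nonnegative real and imaginary parts. Hence $|\Re G_\ell|\le\Re G_0$ and $|\Im G_\ell|\le\Im G_0\le1$. For $u\le1/4$, $\Re G_0$ is of order $\log(1/u)$.

It follows that $\Re\varphi$ increases, so the range $u\ge1/4$ contributes an exponentially small amount. For $u\le1/4$ put $L=u\log(1/u)$. Then $\Re\varphi-1$ is of order $L$, and $|\Im\varphi|\le u$. Therefore $|\varphi^{-k}|\le e^{-ckL}$ and $|\Im\varphi^{-k}|\le ku\,e^{-ckL}$, which gives
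\[
|\Im[G_\ell\varphi^{-k}]|\le C(1+kL)e^{-ckL}.
\]
The factor $\varphi^{-1}-1$ has real part $O(L)$ and imaginary part $O(u)$. So in the same way
\[
|\Im[G_\ell\varphi^{-k}(\varphi^{-1}-1)]|\le CL(1+kL)e^{-ckL}.
\]
Since $\int_0^{1/4}e^{-c'kL}du=O(1/(k\log k))$ for every $c'>0$, the two integrals are $O(1/(k\log k))$ and $O(1/(k^2\log k))$. The bounds on $b_k$ follow.
\end{proof}

We remove the randomization by comparing the laws of a large part of the tree, in the spirit of \cite{BCFS}.

\begin{proposition}\label{prop:fixed}
For a uniform element of $\cR_n^\circ$ we have $(h,-2W)/\varrho_n\to(\ex,B)$ in law. The convergence is uniform on $[0,1]$ for $h$, and locally uniform on $[0,1)$ for $W$.
\end{proposition}
\begin{proof}
Choose $\eta_n\to0$ so slowly that Lemma~\ref{lem:avg} still holds. Write $\E_{\rm mix}$ for that mixture of sizes, and $\E_m$ for the uniform law of size $m$.

Fix $\varepsilon>0$. Explore the H-labeled tree depth first, revealing both child labels at each vertex, until $k=\lfloor(1-\varepsilon)n\rfloor$ leaves have been visited. The resulting state $\omega$ determines $h$ and $W$ up to leaf $k$. It also contains a list of pending edges.

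Give each tree the weight $\st_c^{\text{size}}$, and let $M(\omega)$ be the total weight of the trees with state $\omega$. By \eqref{eq:mu},
\[
\sum_\omega M(\omega)=\sum_{m\ge k}\mu_m=O(n\mu_n).
\]
Given $\omega$, the pending subtrees are independent weighted H-trees.

Let $p_*$ be the smallest pending label, with ties broken by order, and let $V_*$ be the size of its subtree. Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. Put
\[
\Gamma=\mathbf 1\{-\varrho_n/\delta\le p_*<0\}\,\chi(V_*/n).
\]
Under the mixture, the large pending subtrees converge to the excursions of $\ex$ above its running minimum after time $1-\varepsilon$. By Lemma~\ref{lem:rays}, their labels divided by $\varrho_n$ converge to the increments of $-B/2$ over these excursions. Almost surely some of these increments are negative. Since $B$ is continuous, a label of order $\varrho_n$ requires a size of order $n$. Hence $\liminf_n\E_{\rm mix}\Gamma\to1$ as $\delta\to0$.

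Let $F$ be a function of $\omega$ with values in $[0,1]$. Let $V'$ be the total size of the other pending subtrees. Then
\[
\mu_m\E_m[F\Gamma]=\sum_{\omega:\,-\varrho_n/\delta\le p_*<0}F(\omega)M(\omega)\sum_j\Prob(V'=j)\,\psi_{p_*}(m-k-j),
\]
where $\psi_p(i)=\chi(i/n)\Prob(V_p=i)$ for $i\geq0$ and $\psi_p(i)=0$ otherwise. Here $p_*^2\le2n\log n/\delta^2$. By Lemma~\ref{lem:local}, $\psi_{p_*}$ is Lipschitz with constant $C_\delta/n^2$.

For $n\le m\le(1+\eta_n)n$ we obtain $|\mu_m\E_m[F\Gamma]-\mu_n\E_n[F\Gamma]|=O(\eta_n\mu_n)$. Since $\mu_m\sim\mu_n$,
\[
\E_nF\ge\E_n[F\Gamma]=\E_{\rm mix}[F\Gamma]+o(1)\ge\E_{\rm mix}F-\E_{\rm mix}[1-\Gamma]+o(1).
\]
Apply this to $F$ and to $1-F$, and let $\delta\to0$. The two laws of $\omega$ are thus asymptotically equal in total variation. This gives the convergence on $[0,1-\varepsilon]$. Reflection in a vertical line preserves the uniform law and reverses $h$, so $h$ is also tight near time $1$.
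\end{proof}

\subsection{From labels to abscissas}
\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The chord tree is the tree above with its root edge and leaf edges contracted. So the first function of the rescaled coding pair converges to $\ex$. A quarter turn preserves the uniform law on $\cR_n^\circ$ and the parametrization $\beta$. Hence $d_x/\varrho_n$ is tight on the boundary, and along a subsequence $x\circ\beta/\varrho_n$ converges jointly to a continuous function $z$. By Proposition~\ref{prop:crit} it remains to show that $z=B$.

Fix $t_*$ and plain levels $r<r'<\ex(t_*)$. Consider the rows on the spine towards $t_*$ between the heights $r\varrho_n$ and $r'\varrho_n$. As in section~\ref{sec:donsker}, regularity gives $\delta>0$ such that their labels are at least $\delta\varrho_n$ in absolute value.

Split these rows into a bounded number of runs, so that the number of leaves beyond the row changes by at most $\kappa n$ within a run. For small $\kappa$, the walk $W$ varies by less than $\delta\varrho_n/10$ over the leaves that branch off a run on either side. In particular the labels in a run have one sign.

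Let $\xi$ be the function on the disk that counts, with signs, the downward rays crossed from left to right on the way from the root corner. It is well defined because every ray separates the disk. For a row $e$, let $u(e)$ be the value of $\xi$ at the end wall that $\beta$ meets first. If $e$ has H-label $p$, the value at the other wall is $u(e)-p+\operatorname{sgn}p$. Let $w(e)$ be the value of $W$ just before the leaves beyond $e$.

Consider a step of the spine from $e$ to a child $e'$ of the same sign. If $e'$ is the first child, the two rows share their first wall. Then $u$ and $w$ do not change. Neither does the shift, since both edges are positive or both lie on one path. If $e'$ is the second child, the rows share their second wall. Then $u$ changes by the change in H-label, and $w$ by minus the change in Q-label. In both cases $u+w$ changes exactly as the shift does, so it varies by $O(\log n)$ along a run.

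At a step with a change of sign, the corresponding walls are separated by at most one horizontal side. By Lemma~\ref{lem:rays}, $u+w$ changes there by $O(\log n)$. Thus $u+w$ is constant up to $O(\log n)$ on the whole portion of the spine.

Next consider $x-2\xi$, which is constant along vertical segments. By Lemma~\ref{lem:rays}, each of our rows has length $O(\varrho_n)$, and $x-2\xi$ oscillates on it by $O(\sqrt{\varrho_n\log n})$.

Within a run, the value of $\xi$ on each wall varies by less than $\delta\varrho_n/5$. So there is an integer $j$ such that every row of the run contains a ray separating $\xi=j$ from $\xi=j+1$. Consecutive rows of the run are stacked, with the narrower one inside the span of the wider one. These rays are therefore one and the same, and a single vertical segment crosses the whole run.

Between two runs, both rows are joined by vertical segments to the widest row at their common vertex. Hence $x-2\xi$ is constant up to $o(\varrho_n)$ on all the rows considered.

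The abscissa of the first wall of $e$ is thus $-2w(e)$ plus a constant, up to $o(\varrho_n)$. In the limit, $z(s_{r'})-z(s_r)=B(s_{r'})-B(s_r)$. Letting $r\downarrow0$ and $r'\uparrow\ex(t_*)$ gives $z=B$.

For the rectilinear disk, the widths are independent standard exponentials times a common factor $1+o(1)$. Between two vertices, each of $d_x$, $d_y$ and the difference of abscissas is a signed sum of $O(\varrho_n)$ distinct widths. By Bernstein's inequality and a union bound, all these sums are within $o(\varrho_n)$ of their values for unit widths. So Proposition~\ref{prop:crit} applies again.
\end{proof}

\section{The Brownian flat disk}\label{sec:props}
\begin{proof}[Proof of Theorem~\ref{thm:props}]
We realize $\BD$ as an almost sure limit of flat disks. It is then CAT(0). In a flat disk, $f$ is an isometry from any ball that avoids the boundary onto a Euclidean ball. This passes to the limit at every point outside $\beta(\Sc)$.

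For the topology we use Moore's theorem, as in \cite{LGP}. Place $\Sc$ on the unit circle. The convex hulls of the classes of $\sim$ partition the closed unit disk \cite{LGP}. Map the hull of $\tau$ to $\{\tau\}\times I_\tau$ by interpolating $B$ affinely. This map is onto $\BD$, and it is continuous because $\sim$ is closed. By regularity its fibers are points or segments, and each meets the circle at most once.

Adding the points outside the disk as singletons gives an upper semicontinuous decomposition of the sphere into non-separating continua. By Moore's theorem the quotient is a sphere. In it, $\BD$ is the closure of one side of the Jordan curve $\beta$. So $\BD$ is a closed disk with boundary $\beta(\Sc)$.

Rotation invariance follows by applying Theorem~\ref{thm:donsker} to a sequence of lists and to its rotated copy.

The fibers of $\BD\to T_\ex$ are convex, so a geodesic runs monotonically over a segment of $T_\ex$. On compact parts of the interior of this segment, the sign in \eqref{eq:Y} changes finitely often, by regularity. So $y$ varies there at unit speed, in finitely many monotone pieces. It follows that $\delta_{\pi/2}=d_\ex$ and that $f$ preserves the length of geodesics. The first fact and rotation invariance give (ii). The second fact and $\int_0^\pi|\cos\theta|\,d\theta=2$ give the integral formula in (iii).

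Since $\E\,\ex(t)=\sqrt{8t(1-t)/\pi}$, the mean distance is $\sqrt{2\pi t(1-t)}$. The vector $f(\beta(t))$ is rotation invariant with first coordinate $B_t$. It is therefore Gaussian, and its mean norm is $\sqrt{\pi t(1-t)/2}$.

Finally, $d_2\le\delta_0+\delta_{\pi/2}$ on the boundary. By (ii), $\beta$ is H\"older continuous of every exponent below $1/2$, so its image has dimension at most $2$. It has a $1$-Lipschitz map onto the CRT, which has dimension $2$.
\end{proof}

\section{Sampling and outlook}\label{sec:outlook}
\subsection{Sampling}
Section~\ref{sec:trees} gives an exact sampler for polygons with given sides. Shuffle the sides and shift them cyclically to the lowest point. Then parse the word into a tree by Lemma~\ref{lem:words}, and order each vertex by \eqref{eq:left}. For large $n$ this produces an approximation of $\BD$, with no rejection step.

\subsection{Outlook}
\subsubsection*{Conformal description}
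The signed chord lengths of $\BD$ are the increments of $B$ over the sub-excursions of $\ex$. This is the fixed-duration form of the process of \cite{ADS}, which Ang \cite{Ang} finds in flat JT gravity. We therefore expect the interior of $\BD$ to be Ferrari's JT disk with fixed renormalized boundary length. We have not proved this identification.

\subsubsection*{Other polygons}
Theorem~\ref{thm:donsker} assumes generic sides, so it does not cover Ferrari's square-tiled disks of fixed perimeter. Proposition~\ref{prop:crit} reduces their convergence to that of the coding pair. It would also be natural to let some sides stay macroscopic, or to take heavy-tailed sides, where other limits should appear.

\subsubsection*{Area}
Our topology controls distances but not the area near the boundary. The joint limit of the disk and its renormalized area is not treated here.

\end{document}
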